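\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[left=2.2cm,right=2.2cm,top=2cm,bottom=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Psp}{\mathscr{P}}
\newcommand{\Ball}{\mathscr{B}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DT}{D^{\mathbf{Tan}}}
\newcommand{\DS}{D^{\mathbf{Sol}}}
\newcommand{\DA}{D^{\mathbf{Alex}}}
\newcommand{\DM}{D^{\mathrm{AM}}}
\newcommand{\DC}[1]{\textup{DC}$_{#1}$}
\newcommand{\sDC}[1]{$\sigma$-\DC{#1}}
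\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}\quad}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ent}{Ent}
\setlist[enumerate,1]{label=\roman*)}

\title{Universality of Brenier potentials:\\ tangent cones and Alexandrov's theorem for arbitrary measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varphi$ be the convex potential of the optimal plan from an arbitrary measure $\mu$ to an absolutely continuous one. We show that at $\mu$-almost every point, the Taylor remainder of any convex function is bounded by a multiple of that of $\varphi$. At first order, this implies that a single optimal plan splits mass in all the directions of the centred tangent cone. We deduce necessary and sufficient conditions for existence and uniqueness in Brenier's polar factorization, and a characterization of the sets covered by countably many DC surfaces. At second order, the range of the differential of a Brenier map depends only on its target. We prove that this range is exactly the bundle along which Alexandrov's theorem holds for the measure $\mu$.
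\end{abstract}

\section*{Introduction}

Gigli \cite{Gig11} proved that all optimal plans issued from $\mu\in\Psp_2(\R^d)$ are induced by maps precisely when $\mu$ gives no mass to DC hypersurfaces, that is, to graphs of differences of convex functions. Building on this theorem and on a computation of Lott \cite{Lot17}, Aussedat \cite{Aus25} described the directions in which an arbitrary $\mu$ can be split. They form a field of subspaces $\DT$, normal to a family of DC surfaces, which determines the centred part of the geometric tangent cone. Both results quantify over all targets, and obtain splitting from a convex function tailored to each surface. They do not say what happens for a target given in advance, and they only concern the first derivatives of convex functions. The aim of this work is to show that one convex function is worse than all the others, at $\mu$-almost every point, in every direction and at every small scale. It is the potential of the optimal plan from $\mu$ to \emph{any} absolutely continuous measure.

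\medskip

The following statement collects Theorems \ref{res:dom}, \ref{res:split}, \ref{res:range}, \ref{res:alex} and Proposition \ref{res:converse}. Call \emph{stress} a finite measure $T$ with values in symmetric positive semidefinite matrices whose divergence is a finite measure. Let $\DA$ be the smallest field of subspaces containing the range of $dT/d\mu$ for every stress $T$. Like $\DT$, it depends only on $\mu$.

\begin{theorem*}
Let $\mu,\rho\in\Psp_2(\R^d)$ with $\rho$ absolutely continuous. Let $\nabla u$ be the Brenier map from $\rho$ to $\mu$, and $\varphi=u^*$. Let $\psi:\R^d\to\R$ be convex, and $\sigma$ be a Borel selection of $\partial\psi$. For $\rho$-almost every $p$, the following holds at $x=\nabla u(p)$.
\begin{enumerate}
\item There is $C<\infty$ such that for all $y$ near $x$,
\[
\psi(y)-\psi(x)-\ps{\sigma(x)}{y-x}\leqslant C\big(\varphi(y)-\varphi(x)-\ps{p}{y-x}\big).
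\]
\item The affine hull of $\partial\varphi(x)$ is $p+\DT(x)$. The optimal plan spreads the mass located at $x$ over this space in an absolutely continuous way.
\item The range of $D^2u(p)$ is $\DA(x)$.
\item There is a quadratic form $Q$ on $\DA(x)$ such that for $y\in\partial u(p+q)$ and $q\to0$,
\[
\psi(y)=\psi(x)+\ps{\sigma(x)}{y-x}+\tfrac12\,Q\big(D^2u(p)q\big)+o(|q|^2).
\]
In all directions outside $\DA(x)$, the second derivative of $\varphi$ is infinite.
\end{enumerate}
\end{theorem*}

Point ii) turns Gigli's theorem into a zero-one law: if the optimal plan from $\mu$ to one absolutely continuous measure is induced by a map, then so are the optimal plans from $\mu$ to all measures. It also determines exactly which maps have a polar factorization, and when it is unique (Corollary \ref{res:polar}). Together with a Frostman-type lemma, it shows that \emph{a Borel set is covered by countably many DC hypersurfaces if and only if the gradient of every $C^1$ convex function maps it to a Lebesgue null set} (Theorem \ref{res:sets}).

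Points iii) and iv) extend Alexandrov's theorem to arbitrary measures. Every convex function has, almost everywhere, a second order expansion along a surface tangent to $\DA$. The surface does not depend on the function, and the bundle cannot be enlarged. This is a second order counterpart of the extension of Rademacher's theorem by Alberti and Marchese \cite{AM16}.

\medskip

For instance, let $\mu$ be the length measure on a planar $C^1$ curve which meets every DC curve in a null set, as in \cite[Example C]{Aus25}. Then $\DT=\DA=\{0\}$. Hence every Brenier map from a density onto this curve is essentially injective, and yet its differential vanishes almost everywhere. If instead $\mu$ is any nonatomic measure on a DC curve, however singular, then almost every fibre of every such map is one-dimensional.

In dimension one, take $\rho$ uniform on $[0,1]$, so that $u'$ is the quantile function and $\varphi''=\mu$. Then i) follows from the differentiation of the measure $\psi''$ with respect to $\mu$. Point ii) says that $u'$ is flat exactly above the atoms, and iii) says that $u''$ vanishes exactly above the singular part. In higher dimension $\mu$ only prescribes the determinant of $D^2\varphi$, and the content of the theorem is that this suffices.

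\medskip

Let us describe the closest earlier results. Brenier \cite{Bre91} obtained the polar factorization of maps whose law is absolutely continuous, an assumption weakened by \cite{McC95,Gig11}. Burton and Douglas \cite{BD03} showed that uniqueness amounts to the essential injectivity of $\nabla u$, and gave maps with no factorization. Caravenna and Daneri \cite{CD10} proved that the Lebesgue measure has absolutely continuous conditional measures on the faces of a convex function. This is the second half of ii), of which we give a short proof. The new fact in ii) is that the dimension and the direction of the faces can be read off $\mu$.

The proof of i) is a contact set argument of Alexandrov--Bakelman--Pucci type, with $\varphi$ in the role of the paraboloid. Such generalized paraboloids are classical for the linearized Monge--Amp\`ere equation \cite{CG97,GT06}, where $\det D^2\varphi$ is pinched or satisfies a doubling condition. Here it is an arbitrary measure. The volume estimate that we use is a form of the density bound along generalized geodesics \cite[Chapter 9]{AGS08}. In iii), testing positive tensors against a Brenier potential is an idea of Serre \cite{Ser18}, and the construction of a stress from $D^2u$ is close to the Stein kernels of Fathi \cite{Fat19}. Expansions of a convex function along a curved surface appear in nonsmooth optimization \cite{LOS00}.

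\medskip

Section \ref{sec:dom} proves the comparison i), with a sharp constant. Section \ref{sec:first} draws its consequences at first order. Section \ref{sec:second} deals with the second order, and places the Alberti--Marchese bundle between $\DA$ and $(\DT)^\perp$. The proofs of two lemmas are postponed to the Appendix.

\tableofcontents

\section{Preliminaries}

The Lebesgue measure is denoted by $\Leb$, and $|A|=\Leb(A)$. Unless a measure is named, ``null'' and ``almost every'' refer to $\Leb$. The notation $dT/d\mu$ stands for the density of the part of $T$ that is absolutely continuous with respect to $\mu$. The \emph{direction} of a nonempty convex set $C$ is $\dir C=\operatorname{span}(C-C)$. Borel images of Borel sets are analytic, hence universally measurable; we use this without comment.

\paragraph{Convex functions.}
Convex functions are proper and lower semicontinuous on $\R^d$. They may take the value $+\infty$, except those named $\psi$, which are finite. If $s\in\partial f(x)$, the \emph{remainder} of $f$ is
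\[
R_f^{x,s}(y)=f(y)-f(x)-\ps{s}{y-x}\geqslant0 .
\]
Throughout, $u$ is convex, $U$ is the interior of its domain, and $\varphi=u^*$. If $p\in\partial\varphi(x)$, then
\begin{equation}\label{eq:conj}
R_u^{p,x}(p+q)\geqslant\ps{q}{y-x}-R_\varphi^{x,p}(y),\qquad\text{with equality if } y\in\partial u(p+q).
\end{equation}
A point $p\in U$ is an \emph{Alexandrov point} of $u$ if $y=\nabla u(p)+D^2u(p)q+o(|q|)$ for $y\in\partial u(p+q)$. At such a point, $u$ has a second order Taylor expansion. Almost every point of $U$ is of this kind, and $D^2u$ is the density of the distributional Hessian $[D^2u]$, which is a positive semidefinite measure \cite[Chapter 14]{Vil09}. Up to a null set, $U$ is covered by countably many compact sets of Alexandrov points on which $\nabla u$ is Lipschitz \cite[3.1.8]{Fed69}.

A \emph{selection} of $\partial\psi$ is a Borel map $\sigma$ with $\sigma(x)\in\partial\psi(x)$ for all $x$. There is a sequence of selections whose values are dense in each $\partial\psi(x)$. We will use the following case of the extension theorem of Azagra and Mudarra \cite{AM17}.

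\begin{theorem*}[$C^1$ convex extension]
Let $K$ be compact and $\sigma$ be a selection of $\partial\psi$ that is continuous on $K$. Assume that $\sigma(x)=\sigma(y)$ whenever $x,y\in K$ and $R_\psi^{x,\sigma(x)}(y)=0$. Then there is a convex $\widetilde\psi\in C^1(\R^d)$ with $\nabla\widetilde\psi=\sigma$ on $K$.
\end{theorem*}

The last assumption holds if $\psi$ is strictly convex, and also if $\psi$ is differentiable at each point of $K$.

\paragraph{DC sets.}
A set is \DC{k} if, after a permutation of the coordinates, it is the graph of a map from $\R^k$ to $\R^{d-k}$ whose components are differences of convex functions. It is \sDC{k} if it is contained in a countable union of such sets. By Zaj\'i\v{c}ek's theorem \cite{Zaj79}, a set is \sDC{k} if and only if it is contained in
\[
J_k(\psi)=\{x \mid \dim\partial\psi(x)\geqslant d-k\}
\]
for some convex $\psi$. One may take $\psi$ Lipschitz: choose Lipschitz convex functions equal to $\psi$ on larger and larger balls, and sum them with small weights.

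\paragraph{Optimal transport and tangent cones.}
Let $\mu,\rho\in\Psp_2(\R^d)$ with $\rho\ll\Leb$. There is a convex $u$ with $\nabla u_\#\rho=\mu$, and $(\nabla u,id)_\#\rho$ is the only optimal plan between $\mu$ and $\rho$ \cite{Bre91,McC95}. We call $\nabla u$ the \emph{Brenier map}, and write $\rho=\int\rho_x\,d\mu(x)$ for the disintegration along it. If $\rho$ is uniform on the unit ball, we take $u=+\infty$ outside the closed ball, so that $\varphi$ is $1$-Lipschitz.

A measure field is a measure $\xi(dx,dv)\in\Psp_2(\R^d\times\R^d)$ with first marginal $\mu$. It is \emph{centred} if its conditional measures have barycenter zero. The tangent cone is the closure, for the fibrewise Wasserstein distance, of the fields $(x,\lambda(y-x))_\#\gamma$, where $\lambda\geqslant0$ and $\gamma$ is an optimal plan issued from $\mu$.

\begin{theorem*}[{\cite[Remark 3.2, Theorems 3.10 and 4.10]{Aus25}}]
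The centred part of a tangent field is tangent. There is a measurable field of subspaces $\DT$ such that a centred field is tangent if and only if it is concentrated on $\{v\in\DT(x)\}$. For each $k$, the set $\{\dim\DT\geqslant d-k\}$ is, up to $\mu$-null sets, the largest \sDC{k} set.
\end{theorem*}

We set $\DS=(\DT)^\perp$. This theorem will be used through the next lemma.

\begin{lem}\label{res:link}
For every Lipschitz convex $\psi$, one has $\dir\partial\psi\subset\DT$ $\mu$-almost everywhere. Equality holds for some Lipschitz and strictly convex $\psi$.
\end{lem}

\begin{proof}
If $\sigma,\sigma'$ are selections of $\partial\psi$, the plan $\frac12[(id,\sigma)_\#\mu+(id,\sigma')_\#\mu]$ is optimal. The centred part of its velocity takes the values $\pm(\sigma-\sigma')/2$, so $\sigma-\sigma'\in\DT$ $\mu$-almost everywhere. A dense sequence of selections gives the inclusion. For each $k$, Zaj\'i\v{c}ek's theorem provides a Lipschitz convex $\psi_k$ such that $J_k(\psi_k)$ contains $\mu$-almost all of $\{\dim\DT\geqslant d-k\}$. Comparing dimensions, equality holds for $\psi=\sum_k\psi_k+\sqrt{1+|\cdot|^2}$.
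\end{proof}

\section{Domination of convex functions}\label{sec:dom}

No measure is fixed in this section: $u$ is any convex function. Given $\psi$, a selection $\sigma$ and $\eps>0$, let $G_\eps$ be the set of $p\in U$ at which $u$ is differentiable and
\begin{equation}\label{eq:dom}
\eps\,R_\psi^{x,\sigma(x)}(y)\leqslant R_\varphi^{x,p}(y)\qquad\text{for all }y\in\R^d,\text{ where }x=\nabla u(p).
\end{equation}
This condition says that $x$ attains the supremum defining $(\varphi-\eps\psi)^*(p-\eps\sigma(x))$, so $G_\eps$ is a Borel set.

\begin{theorem}[Domination]\label{res:dom}
Let $\psi$ be convex and $1$-Lipschitz, and let $B\subset U$ be an open ball of radius $R$. For $0<\eps<R$,
\[
|G_\eps\cap B|\geqslant(1-\eps/R)^d\,|B|.
\]
In particular, almost every $p\in U$ satisfies \eqref{eq:dom} for some $\eps>0$.
\end{theorem}

A finite convex function agrees with a Lipschitz one on any given ball, so this implies point i) of the main theorem.

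\begin{rem}[Sharpness]
Equality holds when $B$ is the unit ball, $\varphi=\psi=|\cdot|$ and $\sigma(0)=0$.
\end{rem}

\begin{rem}[A maximal inequality]
Let $\rho$ be uniform on the unit ball and $\mu=\nabla u_\#\rho$. Add the inequalities \eqref{eq:dom} at $y=x\pm h$. We find that outside a set of $x$ of $\mu$-measure at most $d/t$,
\[
\psi(x+h)+\psi(x-h)-2\psi(x)\leqslant t\,\big(\varphi(x+h)+\varphi(x-h)-2\varphi(x)\big)\qquad\text{for all }h\in\R^d .
\]
\end{rem}

\subsection{Expansion of volume}

\begin{lem}\label{res:expand}
Let $v$ be convex, $\psi$ be strictly convex, and $\sigma$ be a selection of $\partial\psi$. At the points where $v$ is differentiable, set $S(r)=r+\sigma(\nabla v(r))$. Then $|S(A)|\geqslant|A|$ for every Borel set $A$ of such points. In particular, the preimage of a null set by $S$ is null.
\end{lem}

\begin{proof}
By Lusin's theorem and inner regularity, we may assume that $A$ is a compact set of Alexandrov points of $v$, on which $\nabla v$ is Lipschitz and $\sigma\circ\nabla v$ is continuous. Since $\nabla v$ is a quotient map from $A$ onto the compact set $K=\nabla v(A)$, the selection $\sigma$ is continuous on $K$. Mollifying a $C^1$ convex extension gives smooth convex functions $\psi_n$ with $\nabla\psi_n\to\sigma$ uniformly on $K$. Let $S_n=id+\nabla\psi_n\circ\nabla v$ on $A$.

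The map $S_n$ is injective. Indeed, suppose $S_n(r)=S_n(r')$, and let $x=\nabla v(r)$, $x'=\nabla v(r')$. The nonnegative numbers $\ps{r-r'}{x-x'}$ and $\ps{\nabla\psi_n(x)-\nabla\psi_n(x')}{x-x'}$ sum to zero, so both vanish. As $\psi_n$ is convex and differentiable, this forces $\nabla\psi_n(x)=\nabla\psi_n(x')$, and then $r=r'$.

The Jacobian of $S_n$ is $\det(I+D^2\psi_n\,D^2v)$. It is at least $1$, because a product of two positive semidefinite matrices has nonnegative eigenvalues. By the area formula, $|S_n(A)|\geqslant|A|$. Every open neighbourhood of the compact set $S(A)$ contains $S_n(A)$ for large $n$, so $|S(A)|\geqslant|A|$.
\end{proof}

\subsection{The contact set}

\begin{proof}[Proof of Theorem \ref{res:dom}]
We may assume that $\psi$ is strictly convex. Indeed, replacing $\psi$ by $(\psi+\eta\sqrt{1+|\cdot|^2})/(1+\eta)$, the selection accordingly, and $\eps$ by $(1+\eta)\eps$ only makes $G_\eps$ smaller, and we can then let $\eta\to0$.

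Write $B=\Ball(p_0,R)$ and $B'=\Ball(p_0,R-\eps)$, and define the convex function
\begin{equation}\label{eq:v}
v(r)=\sup_{y\in\R^d}\big[\ps{r}{y}-\varphi(y)+\eps\psi(y)\big].
\end{equation}
For each $R'<R$, the function $u$ is bounded on $\overline\Ball(p_0,R')$, so $\varphi(y)\geqslant\ps{p_0}{y}+R'|y|-C$. Hence the supremum is finite and attained for $r\in B'$. Any maximizer belongs to $\partial v(r)$.

Let $v$ be differentiable at $r\in B'$, and set
\begin{equation}\label{eq:rxp}
x=\nabla v(r),\qquad p=r+\eps\sigma(x)\in B .
\end{equation}
Then $x$ is the maximizer, which reads
\[
\varphi(y)-\varphi(x)-\ps{p}{y-x}\geqslant\eps R_\psi^{x,\sigma(x)}(y)\geqslant0\qquad\text{for all }y .
\]
So $p\in\partial\varphi(x)$, and $p\in G_\eps$ as soon as $u$ is differentiable at $p$. By Lemma \ref{res:expand} applied to $\eps\psi$, the points $p$ obtained in this way fill a set of measure at least $|B'|=(1-\eps/R)^d|B|$.
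\end{proof}

\section{First order: splitting of mass}\label{sec:first}

From now on, $\mu\in\Psp_2(\R^d)$ is arbitrary, and $\nabla u$ is the Brenier map onto $\mu$ from any absolutely continuous $\rho\in\Psp_2(\R^d)$. For $s\in\partial\psi(x)$ one has $R_\psi^{x,\sigma(x)}(y)\geqslant\ps{s-\sigma(x)}{y-x}$. Therefore \eqref{eq:dom} implies
\begin{equation}\label{eq:incl}
p+\eps\big(\partial\psi(x)-\sigma(x)\big)\subset\partial\varphi(x).
\end{equation}

\begin{theorem}\label{res:split}
For $\mu$-almost every $x$, one has $\dir\partial\varphi(x)=\DT(x)$. Moreover, $\rho_x$ is absolutely continuous with respect to the Hausdorff measure of dimension $\dim\DT(x)$ on $\partial\varphi(x)$.
\end{theorem}

\begin{proof}
Let $\psi$ realize equality in Lemma \ref{res:link}. Theorem \ref{res:dom} and \eqref{eq:incl} give $\DT\subset\dir\partial\varphi$ $\mu$-almost everywhere.

For the opposite inclusion, cover $U$ by countably many open balls $B$ with $\overline B\subset U$. The function $\varphi_B(y)=\max_{p\in\overline B}[\ps py-u(p)]$ is convex and Lipschitz, and $\partial\varphi(x)\cap B\subset\partial\varphi_B(x)$. A convex set has the same direction as its intersection with an open ball that it meets. So Lemma \ref{res:link}, applied to each $\varphi_B$, gives $\dir\partial\varphi\subset\DT$ $\mu$-almost everywhere.

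The statement on $\rho_x$ is trivial where $\DT=\{0\}$. Fix $j\geqslant1$. Let $E$ be a Borel set of points $x$ such that $\partial\varphi(x)$ and $\partial\psi(x)$ have dimension $j$ and $\rho_x$ is concentrated on $\{\nabla u=x\}$. Define
\[
P=\Big\{p \ \Big|\ x=\nabla u(p)\in E\ \text{ and }\ \limsup_{n\to\infty}n^j\rho_x\big(\Ball(p,1/n)\big)=\infty\Big\}.
\]
By Lebesgue's differentiation theorem in the affine hull of $\partial\varphi(x)$, the fibre $P_x=P\cap\{\nabla u=x\}$ is $\Hau^j$-null and carries the singular part of $\rho_x$. It is therefore enough to show that $|P|=0$.

Choose selections $\sigma_0,\dots,\sigma_j$ of $\partial\psi$ that are affinely independent at each point of $E$. For $t$ in the standard $j$-simplex, let $\sigma^t=\sum_i t_i\sigma_i$ and $S^t=id+\sigma^t\circ\nabla u$. Then $S^t(p)\in\partial(\varphi+\psi)(\nabla u(p))$. By strict convexity, a given $z$ belongs to $\partial(\varphi+\psi)(x)$ for at most one $x$. So $z\in S^t(P)$ requires $z-\sigma^t(x)\in P_x$ for this $x$, and this only happens for a null set of parameters $t$. By Fubini's theorem, $|S^t(P)|=0$ for almost every $t$. Lemma \ref{res:expand} gives $|P|=0$.
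\end{proof}

\subsection{Optimal maps and polar factorization}

\begin{cor}[Zero-one law]\label{res:01}
The following are equivalent.
\begin{enumerate}
\item The optimal plan from $\mu$ to some absolutely continuous $\rho\in\Psp_2(\R^d)$ is induced by a map.
\item Every optimal plan from $\mu$ to a measure of $\Psp_2(\R^d)$ is induced by a map.
\item $\mu$ gives no mass to \DC{d-1} sets.
\end{enumerate}
\end{cor}

\begin{proof}
That iii) implies ii) is part of Gigli's theorem \cite{Gig11}, and ii) implies i). Under i), the $\rho_x$ are Dirac masses. So $\DT=\{0\}$ $\mu$-almost everywhere by Theorem \ref{res:split}, which is iii).
\end{proof}

Let $(Z,\lambda)$ be a standard Borel probability space, and let $f\in L^2(\lambda;\R^d)$ have law $\mu$. A \emph{polar factorization} of $f$ through $\rho$ is a Borel map $s$ with $s_\#\lambda=\rho$ and $f=\nabla u\circ s$ $\lambda$-almost everywhere. Let $(\lambda_x)_x$ be the disintegration of $\lambda$ along $f$.

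\begin{cor}[Polar factorization]\label{res:polar}
The map $f$ has a polar factorization through $\rho$ if and only if, for every \DC{d-1} set $A$, the measure $\lambda_x$ is nonatomic for $\mu$-almost every $x\in A$. It has exactly one if and only if $f^{-1}(A)$ is $\lambda$-null for every \DC{d-1} set $A$. In particular, neither property depends on $\rho$.
\end{cor}

\begin{proof}
A map $s$ is a polar factorization if and only if $s_\#\lambda_x=\rho_x$ for $\mu$-almost every $x$. Let $E=\{\DT\neq\{0\}\}$, the essentially largest \sDC{d-1} set. By Theorem \ref{res:split}, $\rho_x$ is nonatomic on $E$ and is a Dirac mass outside $E$. So $s$ is prescribed outside $f^{-1}(E)$, and $\lambda_x$ must be nonatomic on $E$.

Assume the latter, and identify $Z$ with a Borel subset of $[0,1]$. For $\mu$-almost every $x\in E$, the variable $\tau(z)=\lambda_{f(z)}([0,z])$ is uniform under $\lambda_x$. Choose a Borel map $\theta$ such that $\theta(x,\cdot)$ sends the uniform law to $\rho_x$. For any $a\in\R$, setting $s=\theta(f,\tau+a\bmod1)$ on $f^{-1}(E)$ gives a polar factorization. If these maps agreed for all rational $a$, then $\theta(x,\cdot)$ would be essentially constant for $\mu$-almost every $x\in E$. This is only possible if $\mu(E)=0$.
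\end{proof}

\subsection{Characterization of $\sigma$-DC sets}

To pass from measures to sets, we need the following lemma of Frostman type, proved in the Appendix.

\begin{lem}\label{res:frostman}
Let $0\leqslant k\leqslant d-1$. An analytic set that is not \sDC{k} contains the support of a compactly supported probability measure which gives no mass to \DC{k} sets.
\end{lem}

\begin{theorem}\label{res:sets}
Let $A\subset\R^d$ be analytic and $0\leqslant k\leqslant d-1$. Then $A$ is \sDC{k} if and only if
\begin{equation}\label{eq:sets}
\big|\partial\varphi\big(A\setminus J_k(\varphi)\big)\big|=0\qquad\text{for every convex }\varphi:\R^d\to\R .
\end{equation}
Moreover, $A$ is \sDC{d-1} if and only if $|\nabla\varphi(A)|=0$ for every convex $\varphi\in C^1(\R^d)$.
\end{theorem}

\begin{proof}
Suppose $A\subset J_k(\psi)$ with $\psi$ Lipschitz, and let $u=\varphi^*$. Almost every $p\in\partial\varphi(\R^d)$ lies in $U$, belongs to $\partial\varphi(x)$ only for $x=\nabla u(p)$, and satisfies \eqref{eq:incl}. For such $p$, $x\in A$ implies $x\in J_k(\varphi)$. This proves \eqref{eq:sets}. If $\varphi$ is $C^1$ and $k=d-1$, it reads $|\nabla\varphi(A)|=0$.

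Suppose that $A$ is not \sDC{k}. Take $\mu$ from Lemma \ref{res:frostman}, and $\rho$ uniform on the unit ball. The corresponding $\varphi$ is finite, and $\mu(J_k(\varphi))=0$ by Zaj\'i\v{c}ek's theorem. So the set in \eqref{eq:sets} contains almost all of the ball. If $k=d-1$, choose a compact $K\subset A\setminus J_{d-1}(\varphi)$ with $\mu(K)>0$. Then $\nabla\varphi$ is continuous on $K$ and $|\nabla\varphi(K)|>0$. A $C^1$ convex extension from $K$ concludes the proof.
\end{proof}

\section{Second order: the Alexandrov bundle}\label{sec:second}

\subsection{The range of the differential of a Brenier map}

\begin{definition}[Stress]
A \emph{stress} is a finite measure $T$ on $\R^d$, with values in symmetric positive semidefinite matrices, whose distributional divergence is a finite vector measure.
\end{definition}

Integrating by parts with a cutoff, one sees that a stress satisfies
\begin{equation}\label{eq:stress}
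\int D^2\psi:dT\leqslant\operatorname{Lip}(\psi)\,\|\dive T\|\qquad\text{for every smooth convex }\psi .
\end{equation}

\begin{theorem}\label{res:range}
There is a measurable field of subspaces $\DA$, unique up to $\mu$-null sets, such that $\im\frac{dT}{d\mu}\subset\DA$ $\mu$-almost everywhere for every stress $T$, with equality for some stress. For any Brenier map $\nabla u$ from an absolutely continuous $\rho$ to $\mu$,
\[
\im D^2u(p)=\DA(\nabla u(p))\qquad\text{for $\rho$-almost every }p .
\]
\end{theorem}

\begin{proof}
Fix $\rho$ and $u$. It suffices to show that every stress satisfies
\begin{equation}\label{eq:range}
\im\frac{dT}{d\mu}(\nabla u(p))\subset\im D^2u(p)\qquad\text{for $\rho$-almost every }p,
\end{equation}
and that one stress satisfies the reverse inclusion. Let $(\kappa_n)$ be a sequence of smooth even mollifiers with supports shrinking to $0$.

\step{A maximal stress}
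Let $\zeta\in C_c^\infty(U)$ be nonnegative. Set $u_n=u*\kappa_n$ near its support, and $T_n=(\nabla u_n)_\#(\zeta D^2u_n\,\Leb)$. For any $C^1$ vector field $g$,
\[
\int Dg:dT_n=\int\zeta\dive(g\circ\nabla u_n)\,dp=-\int\ps{\nabla\zeta}{g\circ\nabla u_n}\,dp .
\]
The $T_n$ are supported in a fixed compact set, their divergences are bounded in mass, and the choice $g=id$ bounds their masses. A subsequence therefore converges to a stress. Since $\nabla u_n\to\nabla u$ and $D^2u_n\to D^2u$ almost everywhere, Fatou's lemma shows that this stress dominates $\nabla u_\#(\zeta D^2u\,\Leb)$.

Sum countably many such stresses with small weights, choosing functions $\zeta$ whose positivity sets cover $U$. We obtain a stress $T\geqslant\nabla u_\#(c\,D^2u\,\rho)$, where $c>0$ $\rho$-almost everywhere. Thus $\frac{dT}{d\mu}(x)\geqslant\int c\,D^2u\,d\rho_x$. It follows that the kernel of $\frac{dT}{d\mu}(x)$ is contained in that of $D^2u(p)$ for $\rho_x$-almost every $p$. This is the reverse of \eqref{eq:range}.

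\step{Reduction of \eqref{eq:range}}
Let $T$ be any stress, $B$ be an open ball of radius $R$ with $\overline B\subset U$, and $\nu=\nabla u_\#(\Leb|_B)$. The measure $\nabla u_\#(\rho|_B)$ is bounded by $\mu$ and absolutely continuous with respect to $\nu$. So $\theta=d\mu/d\nu$ is positive at $\nabla u(p)$ for $\rho$-almost every $p\in B$. Moreover, $\theta\frac{dT}{d\mu}\,\nu\leqslant T$. By considering truncations of the columns of $(\theta\frac{dT}{d\mu})^{1/2}$, we are reduced to the following claim: \emph{if $b$ is a bounded Borel vector field with $b\otimes b\;\nu\leqslant T$, then $b(\nabla u(p))\in\im D^2u(p)$ for almost every $p\in B$.}

\step{Proof of the claim}
Let $\nu_n=\nu*\kappa_n$, and define $b_n$ by $b_n\nu_n=(b\nu)*\kappa_n$. By the Cauchy--Schwarz inequality, $b_n\otimes b_n\,\nu_n\leqslant T*\kappa_n$. Let now $\nabla u_n$ denote the Brenier map from $\Leb|_B$ to $\nu_n$, with $u_n=+\infty$ outside $\overline B$, and let $\varphi_n=u_n^*$.

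The $u_n$ are uniformly Lipschitz in $B$. By uniqueness of the Brenier map, they converge to $u$ uniformly in $B$, after adding constants. Hence $\nabla u_n\to\nabla u$ almost everywhere, and $[D^2u_n]\to[D^2u]$ weakly as measures in $B$. Also, $b_n\circ\nabla u_n\to b\circ\nabla u$ in $L^1(B)$. Indeed, this is clear for continuous $b$, and it extends by density because the linear maps $b\mapsto b_n\circ\nabla u_n$ and $b\mapsto b\circ\nabla u$ are contractions from $L^1(\nu)$ to $L^1(B)$.

Since $\nu_n\ll\Leb$, for almost every $p\in B$ the points $p$ and $\nabla u_n(p)$ are Alexandrov points of $u_n$ and $\varphi_n$ respectively, and the two Hessians are inverse to each other. For $\xi\in C_c(B;\R^d)$, Young's inequality gives
\[
2\int_B\ps{\xi}{b_n\circ\nabla u_n}\,dp\leqslant\int_B\xi\otimes\xi:d[D^2u_n]+\int\ps{D^2\varphi_n\,b_n}{b_n}\,d\nu_n .
\]
The last term is at most $\int D^2(\varphi_n*\kappa_n):dT$. As $\varphi_n$ is $R$-Lipschitz up to a linear function, \eqref{eq:stress} bounds it by $R\|\dive T\|$. In the limit,
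\[
2\int_B\ps{\xi}{b\circ\nabla u}\,dp\leqslant\int_B\xi\otimes\xi:d[D^2u]+R\|\dive T\| .
\]
This extends to bounded Borel $\xi$ by approximation. Let $\xi_0(p)$ be the orthogonal projection of $b(\nabla u(p))$ on $\ker D^2u(p)$, set to zero on a null set carrying the singular part of $[D^2u]$. Taking $\xi=t\xi_0$ gives $2t\int_B|\xi_0|^2\leqslant R\|\dive T\|$ for all $t>0$. So $\xi_0=0$ almost everywhere.
\end{proof}

The dimension of $\DA$ can be read on any geodesic from $\mu$ to a measure of finite entropy $\Ent(\rho)=\int\rho\log\rho$.

\begin{cor}
Assume that $\Ent(\rho)<\infty$, and let $(\mu_t)_{t\in[0,1]}$ be the geodesic from $\mu$ to $\rho$. Then
\[
\lim_{t\searrow0}\frac{\Ent(\mu_t)}{\log(1/t)}=d-\int\dim\DA\,d\mu .
\]
\end{cor}

\begin{proof}
The map $(1-t)\nabla u+t\,id$ has a Lipschitz inverse, and the change of variables formula gives $\Ent(\mu_t)=\Ent(\rho)-\int\log\det(tI+(1-t)D^2u)\,d\rho$. Since $\Ent(\mu_{1/2})>-\infty$, the function $\log\det(I+D^2u)$ is $\rho$-integrable. By dominated convergence, the limit is $\int\dim\ker D^2u\,d\rho$.
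\end{proof}

\subsection{Alexandrov's theorem for an arbitrary measure}

Domination bounds the remainder of $\psi$ by a quadratic term along the Brenier map. To obtain an exact expansion, we differentiate the Hessian of a conjugate function with respect to a parameter. The next lemma, which rests on the polynomial dependence familiar from mixed Monge--Amp\`ere measures, is proved in the Appendix.

\begin{lem}\label{res:rational}
Let $f-|\cdot|^2/2$ be convex, $\psi$ be strictly convex, and $\sigma$ be a selection of $\partial\psi$. For $s\geqslant0$, set $w_s=(f+s\psi)^*$, which has a $1$-Lipschitz gradient, and $S_s=id+s\,\sigma\circ\nabla w_0$. For almost every $z\in\R^d$, there is a smooth matrix-valued function $W$ on $[0,\infty)$ such that, for all rational $s\geqslant0$, $S_s(z)$ is an Alexandrov point of $w_s$ and $D^2w_s(S_s(z))=W(s)$.
\end{lem}

\begin{theorem}\label{res:alex}
Let $\psi:\R^d\to\R$ be convex and $\sigma$ be a selection of $\partial\psi$. For almost every $p\in U$, with $x=\nabla u(p)$, there is a quadratic form $Q$ on $\im D^2u(p)$ such that
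\begin{equation}\label{eq:alex}
R_\psi^{x,\sigma(x)}(y)=\tfrac12\,Q\big(D^2u(p)q\big)+o(|q|^2)\qquad\text{as }q\to0,\text{ uniformly in }y\in\partial u(p+q).
\end{equation}
\end{theorem}

By Theorem \ref{res:range}, for $\rho$-almost every $p$ the matrix $D^2u(p)$ is invertible on $\DA(x)$. For small $h\in\DA(x)$, pick $\Phi(h)\in\partial u(p+D^2u(p)^{-1}h)$. Then $\Phi(h)=x+h+o(|h|)$, and \eqref{eq:alex} becomes
\[
\psi(\Phi(h))=\psi(x)+\ps{\sigma(x)}{\Phi(h)-x}+\tfrac12Q(h)+o(|h|^2).
\]
The surface $\Phi$ does not depend on $\psi$, so $Q$ is linear in the pair $(\psi,\sigma)$.

\begin{proof}
The conclusion is local in $x$ and linear in $(\psi,\sigma)$, and it holds for smooth $\psi$. So we may assume that $\psi$ is strictly convex and $1$-Lipschitz. Fix a ball $B\subset U$ of radius $R$ and a rational $\eps\in(0,R)$. Let $B'$, $v$ and $r\mapsto(x,p)$ be as in \eqref{eq:v} and \eqref{eq:rxp}. We show that \eqref{eq:alex} holds at $p$ for almost every $r\in B'$. By Lemma \ref{res:expand}, it then holds on a subset of $B$ of measure at least $|B'|$, and letting $\eps\to0$ proves the theorem.

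\step{Choice of $r$}
Set $f=v^*+|\cdot|^2/2$, $\widehat\varphi=\varphi+|\cdot|^2/2$ and $\widehat u=\widehat\varphi^{\,*}$. By \eqref{eq:v},
\begin{equation}\label{eq:touch}
f+\eps\psi\leqslant\widehat\varphi,\qquad\text{with equality at }x .
\end{equation}
We use the notation of Lemma \ref{res:rational}. The point $z_0=r+x$ belongs to $\partial f(x)$, so $z_s=S_s(z_0)$ equals $r+x+s\sigma(x)$. In particular $z_\eps=p+x$, and $\nabla\widehat u(z_\eps)=x=\nabla w_\eps(z_\eps)$.

Since $r=z_0-\nabla w_0(z_0)$ is a Lipschitz function of $z_0$, the map $r\mapsto z_0$ pulls null sets back to null sets. By Lemma \ref{res:expand}, so do $r\mapsto z_\eps$ and $r\mapsto p$. Two Lipschitz maps have the same differential almost everywhere on the set where they agree. Hence, for almost every $r\in B'$:
\begin{itemize}[label=$-$]
\item $p$ is an Alexandrov point of $u$;
\item $z_0$ satisfies the conclusion of Lemma \ref{res:rational};
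\item $z_\eps$ is an Alexandrov point of $\widehat u$, and $D^2\widehat u(z_\eps)=W(\eps)$.
\end{itemize}

\step{Expansion}
Fix such an $r$, and write $a=R_f^{x,z_0}$ and $b=R_\psi^{x,\sigma(x)}$. Let $y\in\partial u(p+q)$, and set
\[
\eta=q+y-x=(I+D^2u(p))q+o(|q|).
\]
Then $y=\nabla\widehat u(z_\eps+\eta)$. The equality case of \eqref{eq:conj}, followed by \eqref{eq:touch}, gives
\[
\tfrac12\ps{W(\eps)\eta}{\eta}+o(|\eta|^2)=\ps{\eta}{y-x}-R_{\widehat\varphi}^{x,z_\eps}(y)\leqslant\ps{\eta}{y-x}-a(y)-\eps b(y).
\]
For each rational $s\geqslant0$, the inequality \eqref{eq:conj} for $w_s$ gives
\[
\ps{\eta}{y-x}-a(y)-s\,b(y)\leqslant\tfrac12\ps{W(s)\eta}{\eta}+o(|\eta|^2).
\]
Combining the two, we get
\[
(s-\eps)\,b(y)\geqslant\tfrac12\ps{(W(\eps)-W(s))\eta}{\eta}+o(|\eta|^2).
\]
This is a lower bound on $b(y)$ if $s>\eps$, and an upper bound if $s<\eps$. Let first $q\to0$, then $s\to\eps$ from each side. We obtain $b(y)=-\frac12\ps{W'(\eps)\eta}{\eta}+o(|\eta|^2)$. Thus $b(y)=\frac12\ps{Mq}{q}+o(|q|^2)$ for a positive semidefinite matrix $M$.

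Finally, \eqref{eq:dom} and \eqref{eq:conj} give $\eps b(y)\leqslant R_\varphi^{x,p}(y)\leqslant\ps{q}{y-x}=\ps{D^2u(p)q}{q}+o(|q|^2)$. So $M$ vanishes on $\ker D^2u(p)$, and $\ps{Mq}{q}$ is a quadratic form in $D^2u(p)q$.
\end{proof}

No larger bundle would do, even if the surfaces were allowed to depend on the function.

\begin{prop}[Converse]\label{res:converse}
For $\rho$-almost every $p$, with $x=\nabla u(p)$, and for every $\delta>0$,
\begin{equation}\label{eq:converse}
\frac{R_\varphi^{x,p}(y)}{|y-x|^2}\longrightarrow\infty\qquad\text{as }y\to x\text{ with }\operatorname{dist}\big(y-x,\DA(x)\big)\geqslant\delta|y-x| .
\end{equation}
If $\rho$ is uniform on the unit ball, then $\varphi$ is $1$-Lipschitz, and there is a selection $\sigma$ of $\partial\varphi$ such that \eqref{eq:converse} holds with $\sigma(x)$ in place of $p$ for $\mu$-almost every $x$.
\end{prop}

\begin{proof}
Let $p$ be an Alexandrov point with $\im D^2u(p)=\DA(x)$. In \eqref{eq:conj}, take for $q$ the projection of $t(y-x)$ on $\ker D^2u(p)$. This gives $R_\varphi^{x,p}(y)\geqslant t\delta^2|y-x|^2-o(|y-x|^2)$ for every $t>0$. For the last claim, let $\sigma=\sum_{n\geqslant1}2^{-n}\sigma_n$, where $(\sigma_n)$ is a dense sequence of selections. Then $\sigma(x)$ lies in the relative interior of $\partial\varphi(x)$. So $\sigma(x)=\lambda p+(1-\lambda)p'$ for some $\lambda\in(0,1]$ and $p'\in\partial\varphi(x)$, and $R_\varphi^{x,\sigma(x)}\geqslant\lambda R_\varphi^{x,p}$.
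\end{proof}

\begin{rem}[The surfaces must be curved]
Let $\mu$ be the normalized area on a piece of the saddle $\{x_3=x_1x_2\}$. By Proposition \ref{res:rect} below, $\DA$ is the tangent plane. The function $|x_3-x_1x_2|+x_1^2+x_2^2$ is convex. On each affine tangent plane, it equals $|h_1h_2|+h_1^2+h_2^2$ up to an affine function, so it has no second order expansion there. We do not know in general whether the form $Q$ is independent of the choice of $\rho$.
\end{rem}

\subsection{Relations with other notions of tangency}

Let $\DM$ be the decomposability bundle of $\mu$. We use two facts from \cite{AM16}. Every Lipschitz function is differentiable along $\DM$ $\mu$-almost everywhere. If $N$ is a finite vector measure whose divergence is a finite measure, then $dN/d\mu\in\DM$ $\mu$-almost everywhere.

\begin{prop}\label{res:rect}
One has $\DA\subset\DM\subset\DS$ $\mu$-almost everywhere. For $1\leqslant k\leqslant d-1$, the following are equivalent.
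\begin{enumerate}
\item The three bundles coincide and have dimension $k$, $\mu$-almost everywhere.
\item $\mu$ is concentrated on a set of $\sigma$-finite $\Hau^k$ measure, and $\dim\DA\geqslant k$ $\mu$-almost everywhere.
\item $\mu\ll\Hau^k$, and $\mu$ is concentrated on countably many $k$-dimensional $C^2$ submanifolds.
\end{enumerate}
\end{prop}

\begin{proof}
The first inclusion follows by taking for $N$ the columns of a stress. For the second, the function $\psi$ realizing equality in Lemma \ref{res:link} is differentiable along $\DM$, so $\DM$ is orthogonal to $\dir\partial\psi=\DT$.

Under i), $\mu$ is concentrated on a \sDC{k} set, which gives ii).

Assume iii), and let $M$ be one of the submanifolds. For a small cutoff $\zeta$, the tangent projection multiplied by $\zeta\,\Hau^k|_M$ is a stress. So $\DA(x)\supset T_xM$ for $\mu$-almost every $x\in M$. As $M$ is \sDC{k}, also $\dim\DS\leqslant k$ there, and i) follows.

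Assume ii), and let $E$ be a Borel set of $\sigma$-finite $\Hau^k$ measure carrying $\mu$. Take $\rho$ uniform on the unit ball. By Theorem \ref{res:range}, almost all of the ball is covered by countably many compact sets $P$ with the following properties: $\nabla u$ is Lipschitz from $P$ to $E$, and $\pi D^2u$ has rank $k$ on $P$ for a coordinate projection $\pi:\R^d\to\R^k$. By the coarea formula, a Borel subset of $P$ is null if it meets almost every level set of $\pi\circ\nabla u$ in an $\Hau^{d-k}$-null set. Applying this to preimages of $\Hau^k$-null sets gives $\mu\ll\Hau^k$. Moreover, $E\cap\pi^{-1}(z)$ is countable for almost every $z$ \cite[2.10.25]{Fed69}. For such $z$, the set $\{p\in P\mid\nabla u(p)\notin J_k(\varphi)\}$ meets the level set inside a countable union of convex sets of dimension less than $d-k$. So this set is null, and $\mu$ is concentrated on $J_k(\varphi)$. Up to an $\Hau^k$-null set, $J_k(\varphi)$ is covered by countably many $k$-dimensional $C^2$ submanifolds \cite{Alb94}, which proves iii).
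\end{proof}

The three bundles are unchanged on a Borel set when $\mu$ is restricted to that set. We close with some examples.

\begin{enumerate}[label=\emph{Example \Alph*.},leftmargin=0em,itemindent=5.9em]
\item Let $\mu$ be the product of the Lebesgue measure on $[0,1]$ and the Cantor measure. Then $e_1\otimes e_1\,\mu$ is a stress, and $\DA=\DM=\R e_1$. Since $\mu$ vanishes on sets of dimension one, $\DS=\R^2$.

\item Let $\mu$ be the length measure on a planar $C^1$ curve, and assume that it charges no \DC{1} set. Then $\DM$ is the tangent line and $\DS=\R^2$. If $\DA$ were nontrivial on a set of positive mass, Proposition \ref{res:rect} would make $\mu$ charge a $C^2$ curve. So $\DA=\{0\}$, and both inclusions are strict.

\item For an integral varifold with locally bounded first variation, the tangent projection multiplied by the weight measure and by a cutoff is a stress. The implication from ii) to iii) therefore gives another proof of the covering statement in Menne's second order rectifiability theorem \cite{Men13}.
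\end{enumerate}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{res:rational}]
Since $\partial(f+s\psi)=\partial f+s\,\partial\psi$, one has $\nabla w_s\circ S_s=\nabla w_0$. By Lemma \ref{res:expand}, for each $s$, the point $S_s(z)$ is an Alexandrov point of $w_s$ for almost every $z$. It remains to identify the Hessians.

\step{The $C^1$ case}
Let $\psi$ be any $C^1$ convex function and $\sigma=\nabla\psi$. Then $S_s$ is a homeomorphism of $\R^d$, with inverse $id-s\nabla\psi\circ\nabla w_s$. Consider the Radon measures
\[
\lambda_s=(S_s^{-1})_\#\Leb,\qquad H_s=(S_s^{-1})_\#(D^2w_s\,\Leb)=(D^2w_s\circ S_s)\,\lambda_s .
\]
We claim that both are polynomials in $s\geqslant0$ of degree at most $d$, and that the coefficients of $\lambda_s$ are nonnegative.

If $\psi$ is smooth, then $S_s$ is locally bi-Lipschitz, $DS_s=I+s\,D^2\psi(\nabla w_0)D^2w_0$, and $D^2w_s(S_s)\,DS_s=D^2w_0$ almost everywhere. So $\lambda_s=\det(DS_s)\,\Leb$ and $H_s=D^2w_0\operatorname{adj}(DS_s)\,\Leb$, which proves the claim.

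In general, let $\psi^n$ be mollifications of $\psi$, and mark the corresponding objects by $n$. If $x=\nabla w_s(z)$, then $z+s(\nabla\psi^n-\nabla\psi)(x)\in\partial(f+s\psi^n)(x)$. Hence $|\nabla w^n_s(z)-x|\leqslant s|\nabla\psi^n-\nabla\psi|(x)$. It follows that $\nabla w_s^n$, $S_s^n$ and $(S_s^n)^{-1}$ converge locally uniformly, and that $D^2w_s^n\to D^2w_s$ weakly-$*$ in $L^\infty$. So $\lambda^n_s\to\lambda_s$ and $H_s^n\to H_s$ against $C_c$ functions, for every $s$. By Lagrange interpolation the coefficients converge too, and the claim follows.

Let $j(s,z)$ and $h(s,z)$ be the polynomials obtained by replacing each coefficient of $\lambda_s$ and $H_s$ by its density with respect to $\Leb$. Since $\lambda_0=\Leb$, for almost every $z$ one has $j(\cdot,z)\geqslant1$ on $[0,\infty)$. For each $s$, the identity $h(s,z)=D^2w_s(S_s(z))\,j(s,z)$ holds almost everywhere. We may thus take $W=h(\cdot,z)/j(\cdot,z)$.

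\step{The general case}
By Lusin's theorem, it is enough to consider $z$ in a compact set $A$ on which $\sigma\circ\nabla w_0$ is continuous. As in Lemma \ref{res:expand}, there is a $C^1$ convex function $\widetilde\psi$ whose gradient is $\sigma$ on $\nabla w_0(A)$. The corresponding objects satisfy $\widetilde S_s=S_s$ on $A$ and $\nabla\widetilde w_s=\nabla w_s$ on $S_s(A)$. So $D^2\widetilde w_s=D^2w_s$ almost everywhere on $S_s(A)$. By Lemma \ref{res:expand}, this equality holds at $S_s(z)$ for almost every $z\in A$, and the $C^1$ case applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res:frostman}]
Write the set as $F(Z_0)$, with $Z_0$ Polish and $F$ continuous. Remove from $Z_0$ the union of the open sets whose image is \sDC{k}. By the Lindel\"of property, the image of this union is \sDC{k}. We are left with a nonempty closed set $Z$, in which no nonempty relatively open subset has a \sDC{k} image.

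Let $j=d-k$. For a nonempty compact convex set $C$, let $g(C)$ be the average of $\Hau^j(\pi C)^{1/j}$ over the orthogonal projections $\pi$ of rank $j$. The functional $g$ is continuous and monotone, and it is positive exactly when $\dim C\geqslant j$. By the Brunn--Minkowski inequality, it is concave under Minkowski combinations.

Let $\mathcal K$ be the set of $1$-Lipschitz convex functions vanishing at $0$. It is convex, and compact for locally uniform convergence. The function $G(\psi,z)=g(\partial\psi(F(z)))$ is bounded and upper semicontinuous on $\mathcal K\times Z$, and concave in $\psi$. Therefore
\[
\Lambda(\lambda)=\max_{\psi\in\mathcal K}\int G(\psi,z)\,d\lambda(z)
\]
is convex and upper semicontinuous on the Polish space $\Psp(Z)$.

Let $\delta>0$, and let $O\subset Z$ be nonempty and relatively open. We claim that some probability $\lambda$ on $O$ has $\Lambda(\lambda)<\delta$. Otherwise, for each finite subset of $O$, the minimax theorem \cite{Sio58} would give $\psi\in\mathcal K$ with $G(\psi,\cdot)\geqslant\delta$ on this subset. By compactness, one $\psi$ would satisfy this on all of $O$. Then $F(O)\subset J_k(\psi)$ would be \sDC{k}, a contradiction.

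So the open convex set $\{\Lambda<\delta\}$ contains every Dirac mass in its closure, and it is therefore dense. By Baire's theorem, there is $\lambda$ with $\Lambda(\lambda)=0$. The measure $F_\#\lambda$ vanishes on $J_k(\psi)$ for all $\psi\in\mathcal K$, hence on all \DC{k} sets. It remains to restrict $\lambda$ to a compact set of positive mass and to normalize.
\end{proof}

\begin{thebibliography}{AGS08}\small

\bibitem[Alb94]{Alb94} G. Alberti. On the structure of singular sets of convex functions. \emph{Calc. Var. Partial Differential Equations} 2 (1994), 17--27.

\bibitem[AM16]{AM16} G. Alberti and A. Marchese. On the differentiability of Lipschitz functions with respect to measures in the Euclidean space. \emph{Geom. Funct. Anal.} 26 (2016), 1--66.

\bibitem[AGS08]{AGS08} L. Ambrosio, N. Gigli and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. 2nd ed., Birkh\"auser, 2008.

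\bibitem[Aus25]{Aus25} A. Aussedat. Locality of centred tangent cones in the Wasserstein space. arXiv:2508.10837, 2025.

\bibitem[AM17]{AM17} D. Azagra and C. Mudarra. Whitney extension theorems for convex functions of the classes $C^1$ and $C^{1,\omega}$. \emph{Proc. Lond. Math. Soc.} 114 (2017), 133--158.

\bibitem[Bre91]{Bre91} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem[BD03]{BD03} G. R. Burton and R. J. Douglas. Uniqueness of the polar factorisation and projection of a vector-valued mapping. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003), 405--418.

\bibitem[CG97]{CG97} L. A. Caffarelli and C. E. Guti\'errez. Properties of the solutions of the linearized Monge--Amp\`ere equation. \emph{Amer. J. Math.} 119 (1997), 423--465.

\bibitem[CD10]{CD10} L. Caravenna and S. Daneri. The disintegration of the Lebesgue measure on the faces of a convex function. \emph{J. Funct. Anal.} 258 (2010), 3604--3661.

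\bibitem[Fat19]{Fat19} M. Fathi. Stein kernels and moment maps. \emph{Ann. Probab.} 47 (2019), 2172--2185.

\bibitem[Fed69]{Fed69} H. Federer. \emph{Geometric Measure Theory}. Springer, 1969.

\bibitem[Gig11]{Gig11} N. Gigli. On the inverse implication of Brenier--McCann theorems and the structure of $(\Psp_2(M),W_2)$. \emph{Methods Appl. Anal.} 18 (2011), 127--158.

\bibitem[GT06]{GT06} C. E. Guti\'errez and F. Tournier. $W^{2,p}$-estimates for the linearized Monge--Amp\`ere equation. \emph{Trans. Amer. Math. Soc.} 358 (2006), 4843--4872.

\bibitem[LOS00]{LOS00} C. Lemar\'echal, F. Oustry and C. Sagastiz\'abal. The $\mathcal U$-Lagrangian of a convex function. \emph{Trans. Amer. Math. Soc.} 352 (2000), 711--729.

\bibitem[Lot17]{Lot17} J. Lott. On tangent cones in Wasserstein space. \emph{Proc. Amer. Math. Soc.} 145 (2017), 3127--3136.

\bibitem[McC95]{McC95} R. J. McCann. Existence and uniqueness of monotone measure-preserving maps. \emph{Duke Math. J.} 80 (1995), 309--323.

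\bibitem[Men13]{Men13} U. Menne. Second order rectifiability of integral varifolds of locally bounded first variation. \emph{J. Geom. Anal.} 23 (2013), 709--763.

\bibitem[Ser18]{Ser18} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\bibitem[Sio58]{Sio58} M. Sion. On general minimax theorems. \emph{Pacific J. Math.} 8 (1958), 171--176.

\bibitem[Vil09]{Vil09} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\bibitem[Zaj79]{Zaj79} L. Zaj\'i\v{c}ek. On the differentiation of convex functions in finite and infinite dimensional spaces. \emph{Czechoslovak Math. J.} 29 (1979), 340--348.

\end{thebibliography}

\end{document}
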